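# A Majorizing Measure Theorem for Gaussian Chaos of Every Order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Restricted isometry constants in bilinear inverse problems are suprema of polynomials in Gaussian variables, of degree four in the case of blind deconvolution. We characterize the expectation of such suprema in every degree, up to a factor that depends only on the degree. The characterization follows from a comparison theorem: if arbitrarily dependent random vectors satisfy a family of scalar self-normalized inequalities, then their tensor product is dominated in the convex order by a tensor product of independent Gaussian vectors. In order one, this is Talagrand's subgaussian comparison theorem. We also show that the more obvious extension, which assumes domination of all scalar moments, is false in order three. The proof combines rate-distortion chaining with a dimension-free relation between small-ball probabilities and partition rank.

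## 1 Introduction

### 1.1 Chaos processes in subsampled blind deconvolution

In subsampled blind deconvolution one observes $\mathcal A(uv^\top)=\sqrt{n/m}\,S(\Phi u\circledast\Psi v)$, where $\Phi,\Psi$ are Gaussian dictionaries and $S$ keeps $m$ of the $n$ entries. Lee and Junge [1] study quantities of the form
$$\sup_{W\in\mathcal S,\,W'\in\mathcal S'}\big|\langle W',(\mathcal A^*\mathcal A-\mathrm{id})W\rangle\big|.\tag{1.1}$$
This is the supremum of a Gaussian polynomial process of degree four. They note the lack of a theory for such processes. They therefore replace dependent factors by independent ones, in order to apply the second-order bound of Krahmer, Mendelson and Rauhut [2].

Two general questions underlie that step. What determines the supremum of a chaos of high order? When may dependent factors be replaced by independent Gaussian ones?

For a bounded set $T$ of $d$-linear forms on $\mathbb R^n$, put
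$$Z_T(x)=\sup_{A\in T}|A[x^1,\dots,x^d]|,$$
and let $g=(g^1,\dots,g^d)$ consist of independent standard Gaussian vectors. For $d=1$, both questions are answered by Talagrand's majorizing measure theorem and its comparison form [3,4], which van Handel [5] strengthened to the convex order.

For $d\ge2$, chaining gives upper bounds [2,4,6], but these cannot be reversed in general [4]. Lower bounds of Sudakov type are known for $d=2$ [4,7]. The moments of a single chaos were determined by Latała [8]. The vector-valued version, conjectured in [9], was recently proved for $d=2$ [10] and for all $d$ [11]; see also [12,13]. These vector-valued results express the higher moments of $Z_T(g)$ through expected suprema, including $\mathbb EZ_T(g)$ itself. That expectation is our subject. We know of no earlier characterization of it for $d\geq3$.

### 1.2 A subgaussian property for tuples

A *polynomial in $r$ variables* will mean a map $F:(\mathbb R^n)^r\to\mathbb R^n$ that is affine in each vector argument. For $r=0$ it is a constant. Its expansion at $x$ is
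$$F(x+u)=\sum_{J\subset[r]}\partial_JF(x)[u^J].$$
We call $j_xF=(\partial_JF(x))_J$ the *jet* of $F$ at $x$, and set
$$|F|_x^2=\sum_{J\subset[r]}|\partial_JF(x)|^2=\mathbb E|F(x+g)|^2,$$
where $|\cdot|$ is the Hilbert–Schmidt norm.

**Definition 1.1.** A *test* is a function
$$\Lambda(x)=\exp\Big(\langle F(x^{<l}),x^l\rangle-\tfrac12|F|^2_{x^{<l}}\Big),$$
where $l\in[d]$, $x^{<l}=(x^1,\dots,x^{l-1})$, and $F$ is a polynomial in $l-1$ variables. A random tuple $X=(X^1,\dots,X^d)$ is *polynomially subgaussian* if $\mathbb E\Lambda(X)\le1$ for every test $\Lambda$.

Each condition concerns one scalar statistic, in the form familiar from self-normalized processes [14]. No independence or martingale structure is assumed. For $d=1$ this is the usual subgaussian condition. The tuple $g$ is polynomially subgaussian, since $|F|_x\ge|F(x)|$.

### 1.3 Main results

**Theorem 1.2.** *For every $d$ there is a constant $C_d$ such that the following holds. Every polynomially subgaussian tuple $X$ can be coupled with $g$ so that*
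$$X^1\otimes\cdots\otimes X^d=C_d\,\mathbb E\big[g^1\otimes\cdots\otimes g^d\,\big|\,X\big].$$
*In particular, $\|Z_T(X)\|_{L_p}\le C_d\|Z_T(g)\|_{L_p}$ for all $T$ and all $p\ge1$.*

Duality turns this into a deterministic formula. Define
$$\mathfrak m(T)=\inf_\pi\ \sup_x\Big\{Z_T(x)-\int(\Lambda(x)-1)\,d\pi(\Lambda)\Big\},$$
where $\pi$, the majorizing measure, ranges over the finite positive measures on tests.

**Corollary 1.3.** *For every $T$,*
$$\mathbb EZ_T(g)\le\mathfrak m(T)\le C_d\,\mathbb EZ_T(g).$$

*Proof.* The first inequality follows from $\mathbb E\Lambda(g)\le1$.

For the second, average the tests with constant $F\sim N(0,\mathrm{Id})$ and uniform $l$. This gives $\Lambda_0(x)=d^{-1}2^{-n/2}\sum_le^{|x^l|^2/4}$. The laws with $\mathbb E\Lambda_0\le1$ form a weakly compact convex set, on which $\mathbb EZ_T$ is continuous. By Theorem 1.2, the constraints $\mathbb E\min(\Lambda,N)\le1$, for all $\Lambda$ and $N$, force $\mathbb EZ_T\le C_d\mathbb EZ_T(g)$.

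Let $M>C_d\mathbb EZ_T(g)$. The minimax theorem gives a finitely supported $\pi$ such that $\mathbb E[Z_T-\int(\Lambda-1)d\pi]\le M$ whenever $\mathbb E\Lambda_0\le1$. Since $\Lambda_0(0)<1$, this last constraint has a Lagrange multiplier. Absorb it into $\pi$ and evaluate at point masses to get $\mathfrak m(T)\le M$. ∎

Thus every upper bound on $\mathbb EZ_T(g)$ can be certified, up to $C_d$, by a pointwise inequality between $Z_T$ and a mixture of scalar tests.

**Corollary 1.4.** *Let $\mathcal F$ be a bounded family of ordinary real polynomials of degree at most $d$ in a standard Gaussian vector $G$. Then, up to constants depending only on $d$,*
$$\mathbb E\sup_{f\in\mathcal F}|f(G)|\asymp\sup_{f\in\mathcal F}|\mathbb Ef(G)|+\sum_{k=1}^d\mathfrak m\big(\{\mathbb E\nabla^kf(G):f\in\mathcal F\}\big).$$

*Proof.* Hermite expansion and decoupling [9] give this equivalence with the expected supremum of the decoupled chaos in place of $\mathfrak m$. Apply Corollary 1.3. ∎

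After taking real and imaginary parts, the case $d=4$ characterizes the mean of (1.1) for arbitrary bounded deterministic sets $\mathcal S,\mathcal S'$.

One might expect domination of scalar moments to suffice in Theorem 1.2, as it does for centered vectors when $d=1$. It does not.

**Theorem 1.5.** *There are absolute constants $c,C>0$ such that, for every $m\ge2$, there are a triple $X$ and a set $T$ of trilinear forms with the following properties.*

1. *$\|A[X^I]\|_{L_q}\le C\|A[g^I]\|_{L_q}$ for every nonempty $I\subset[3]$, every multilinear form $A$ in the variables indexed by $I$, and every $q\ge2$.*
2. *$\mathbb EZ_T(X)\ge c\,m^{1/6}(\log m)^{-1/2}\,\mathbb EZ_T(g)$.*

To prove Theorem 1.2, we replace the vectors $X^l$ by Gaussian ones one at a time. By duality, each replacement amounts to a chaining inequality for a random polynomial. We split each coefficient of its jet into a part that can be chained and a part of low partition rank. The latter contributes little entropy to the coefficients of the next lower order.

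Section 2 develops the information-theoretic tools, and Section 3 proves the rank estimate. Section 4 contains the proofs of the two theorems. Section 5 discusses their limits.

### 1.4 Notations

The symbol $\lesssim$ hides constants depending only on $d$. The operator norm is $\|\cdot\|$. We write $B[u^J]$ for the contraction of a tensor $B$ with the vectors $u^l$, $l\in J$. Relative entropy and mutual information are $\mathsf D$ and $\mathsf I$. From now on, $G$ denotes a fresh standard Gaussian vector.

Probability spaces are extended as needed. A variable is *drawn from* $W$ if it is generated from $W$ with fresh randomness. We treat infima as attained, since measurable near-minimizers serve equally well.

We use the following standard facts.

* The Gibbs formula: $\log\int e^fd\mu=\sup_\nu\{\int f\,d\nu-\mathsf D(\nu\|\mu)\}$.
* The Gaussian channel bound: $\mathsf I(u;u+G\mid W)\le\frac12\mathbb E|u|^2$.
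* Talagrand's transport inequality [15]: $W_2^2(\nu,\gamma)\le2\sigma^2\mathsf D(\nu\|\gamma)$ for $\gamma=N(0,\sigma^2\mathrm{Id})$.
* Anderson's inequality: $\mathbb Ee^{-|b+AG|^2}\le\mathbb Ee^{-|AG|^2}$.
* Rotfel'd's inequality: for $0<\alpha\le1$, the function $s_\alpha(A)=\sum_i\sigma_i(A)^\alpha$ of the singular values is subadditive.

## 2 Rate-Distortion Estimates

### 2.1 Compression cost and Gaussian width

A *distortion* is an even Borel function $\varphi\ge0$ with $\varphi(0)=0$ and $\varphi(A+B)\le2\varphi(A)+2\varphi(B)$. The cost of compressing $Y$ with side information $W$ is
$$\mathsf R_\varphi(Y\mid W)=\inf_{\hat Y}\big\{\mathsf I(Y;\hat Y\mid W)+\mathbb E\varphi(Y-\hat Y)\big\}.$$
We omit $\varphi$ when $\varphi=|\cdot|^2$. An optimal $\hat Y$ is always drawn from $(Y,W)$. Adding a function of $W$ to $Y$ does not change the cost. The chain rule and data processing give
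$$\mathsf R_\varphi(Y\mid W,W')\le\mathsf R_\varphi(Y\mid W)\le\mathsf R_\varphi(Y\mid W,W')+\mathsf I(Y;W'\mid W),\tag{2.1}$$
$$\mathsf R_\varphi(Y'\mid W)\le2\mathsf R_\varphi(Y\mid W)+2\mathbb E\varphi(Y-Y'),\tag{2.2}$$
$$\mathsf I(A;B\mid W,W')\le\mathsf I(A;B\mid W)+\mathsf I(W';A,B\mid W).\tag{2.3}$$

For a random vector $y\in L_2$, let
$$w(y\mid W)=\sup\mathbb E\langle y,Z\rangle,$$
where the supremum is over all couplings in which $Z$ is standard Gaussian and independent of $W$. This functional is sublinear and continuous on $L_2$.

The next lemma is a form of Liu's rate-distortion integral [16]. Its proof follows Zadik's Bayesian argument [17].

**Lemma 2.1.** $\sum_{j\in\mathbb Z}2^{-j}\mathsf R(2^jy\mid W)\le8\,w(y\mid W)$.

*Proof.* Condition on $W$. Let $Y_s=sy+G$ and $e(s)=\mathbb E|y-\mathbb E[y|Y_s]|^2$. Put
$$V(s)=\sup_{y'}\mathbb E\langle y',Y_s\rangle-s\mathbb E|y|^2,$$
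where $y'$ has the law of $y$. Then $V$ is convex and nonnegative, and $V(0)=w(y)$. An optimal $y'$ can be drawn from $Y_s$. It yields the subgradient $-\frac12\mathbb E|y-y'|^2\le-\frac12e(s)$. Hence $\int_0^\infty e\le2w(y)$.

The I-MMSE identity [18] states that $\mathsf I(y;Y_s)=\int_0^su\,e(u)\,du$. Since $\mathsf R(sy)\le\mathsf I(y;Y_s)+s^2e(s)$, we get $\int_0^\infty\mathsf R(sy)s^{-2}ds\le4w(y)$. Finally, $\mathsf R(sy)$ increases with $s$. ∎

**Lemma 2.2.** *Let $h\sim N(0,\sigma^2\mathrm{Id})$ and $\mathsf I(W;h)<\infty$. One can draw $\hat u$ from $(W,h)$ so that $h-\hat u$ is $N(0,(\sigma^2+1)\mathrm{Id})$ and independent of $W$, and $\mathsf I(\hat u;h\mid W)\le\sigma^2\mathsf I(W;h)$.*

*Proof.* The transport inequality, applied given $W$, provides $u$ such that $h-u$ is $N(0,\sigma^2\mathrm{Id})$ and independent of $W$, and $\mathbb E|u|^2\le2\sigma^2\mathsf I(W;h)$. Take $\hat u=u+G$. ∎

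### 2.2 Removing side information

The first lemma is a rate-distortion analogue of Han's inequality.

**Lemma 2.3.** *For every distortion $\varphi$,*
$$\mathsf R_\varphi(Y\mid W)\lesssim\mathsf R_\varphi(Y\mid W,W_1)+\mathsf R_\varphi(Y\mid W,W_2)+\mathsf I(W_1;W_2\mid W).$$

*Proof.* Condition on $W$, and let $\Theta=(Y,W_1,W_2)$. Let $\hat Y_1$ be optimal for $Y$ given $W_1$. Let $\Theta'=(Y',W_1,W_2')$ be a conditionally independent copy of $\Theta$ given $(W_1,\hat Y_1)$. Let $\hat Y_2$ be optimal for $Y'$ given $W_2'$. Then
$$\mathbb E\varphi(Y-\hat Y_2)\le8\mathbb E\varphi(Y-\hat Y_1)+2\mathbb E\varphi(Y'-\hat Y_2),$$
and
$$\begin{aligned}\mathsf I(\Theta;\hat Y_2)&\le\mathsf I(W_1;W_2')+\mathsf I(\Theta;W_2'\mid W_1)+\mathsf I(\Theta;\hat Y_2\mid W_2')\\&\le\mathsf I(W_1;W_2)+\mathsf I(Y;\hat Y_1\mid W_1)+\mathsf I(Y';\hat Y_2\mid W_2').\qquad∎\end{aligned}$$

The following setting will be used again in Section 4.

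**Setting (S).** A random variable $t$ determines a standard Gaussian tuple $g\in(\mathbb R^n)^r$. The tuples $h_0\sim N(0,2\,\mathrm{Id})$ and $U\sim N(0,\mathrm{Id})$ are independent of each other and of $t$. We put
$$\Omega=(t,h_0,U),\qquad h=h_0+U,\qquad\zeta=g+h_0,\qquad\xi=g+h.$$

**Lemma 2.4.** *In Setting (S), for all random variables $Y,\mathcal B$ and every distortion $\varphi$,*
$$\mathsf R_\varphi(Y\mid\mathcal B)\lesssim\mathsf R_\varphi(Y\mid\mathcal B,t)+\mathsf R_\varphi(Y\mid\mathcal B,\zeta,U)+\mathsf I(\mathcal B;\Omega).$$

*Proof.* Call the right side $p$. Since $U$ is independent of $(t,\zeta)$, Lemma 2.3 together with (2.1) and (2.3) gives $\mathsf R_\varphi(Y\mid\mathcal B,\zeta)\lesssim p$. We now construct a nearly independent substitute for $\zeta$.

Let $\gamma$ be the law of $h_0$. Let $\Gamma$ be the Gaussian coupling of $\gamma$ with itself that has coordinatewise correlation $-1/2$. Borell's reverse hypercontractive inequality [19] gives
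$$\int e^{f\oplus f'}d\Gamma\ge\Big(\int e^{f/2}d\gamma\Big)^2\Big(\int e^{f'/2}d\gamma\Big)^2.$$
By duality for entropic transport, the least value of $\mathsf D(\pi\|\Gamma)$ over couplings $\pi$ of a law $\mu$ with itself is
$$\sup_{f,f'}\Big\{\int(f+f')\,d\mu-\log\int e^{f\oplus f'}d\Gamma\Big\}\le4\mathsf D(\mu\|\gamma).$$
This is an instance of Conforti's inequality [20].

Let $\hat Y$ be optimal given $(\mathcal B,t)$, and put $W=(\mathcal B,t,\hat Y)$. Then $\mathsf I(W;h_0)\le p$. Given $W$, couple $h_0$ with a copy $h_0'$ as above. Draw $Y'$ so that $(W,h_0',Y')$ has the law of $(W,h_0,Y)$, and put $\zeta'=g+h_0'$. Then $\mathbb E\varphi(Y-Y')\le4p$, so (2.2) gives $\mathsf R_\varphi(Y\mid\mathcal B,\zeta')\lesssim p$.

Under the reference law $N(0,\mathrm{Id})\otimes\Gamma$ for $(g,h_0,h_0')$, the variables $\zeta$ and $\zeta'$ are independent. Therefore
$$\mathsf I(\zeta;\zeta'\mid\mathcal B)\le\mathsf I(g;\mathcal B)+4\mathsf I(W;h_0)\lesssim p.$$
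Apply Lemma 2.3. ∎

### 2.3 Subgaussian vectors over a tuple

In this subsection, $\xi$ is any tuple of random vectors, and all vectors have finite moments of every order.

We say that $x$ is *subgaussian over $\xi$ given $t$*, with constant $K$, if every random polynomial $F$ with $\mathbb E|F|_\xi^2<\infty$ satisfies
$$\mathbb E\langle F(\xi),x\rangle\le K\,\mathbb E|F|_\xi^2+\mathsf I(F;\xi,x\mid t).\tag{2.4}$$
We omit "given $t$" when $t$ is constant. By truncation, it suffices to consider $F$ with bounded coefficients. By redrawing $F$ from $(t,\xi,x)$, we may equivalently use $\mathsf I(F;\Omega\mid t)$ for any $\Omega$ that determines $(t,\xi,x)$.

By the Gibbs formula, in a polynomially subgaussian tuple each $X^l$ is subgaussian over $X^{<l}$ with $K=1/2$. We also note three elementary facts.

* **(a)** Up to the constant, the property is preserved by linear combinations of vectors $x$ and by rescaling the components of $\xi$.
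* **(b)** If $x$ is subgaussian over $\xi$, and $h$ is independent of $(\xi,x)$, then $x$ is subgaussian over $\xi+h$. To see this, condition on $h$ and translate $F$.
* **(c)** Property (2.4) implies $\mathbb E[\xi^1\otimes\cdots\otimes\xi^r\otimes x\mid t]=0$. To see this, take $F$ to be a function of $t$, multiply it by $\pm\epsilon$, and let $\epsilon\to0$.

**Lemma 2.5.** *Let the vectors $x,v$ and the tuple $\eta$ be functions of $t$. Suppose that $v$ is subgaussian over $(\xi,x,\eta)$, and that $e$ is subgaussian over $\xi$ given $t$, both with constants $\lesssim1$. Then $v$ is subgaussian over $(\xi,x+e,\eta)$ with constant $\lesssim1$.*

*Proof.* Let $\Omega=(t,\xi,e)$, $z_0=(\xi,x,\eta)$ and $z_1=(\xi,x+e,\eta)$. Take a random $F$ with bounded coefficients, and put $M=\mathbb E|F|_{z_1}^2+\mathsf I(F;\Omega)$. By scaling, it suffices to prove $\mathbb E\langle F(z_1),v\rangle\lesssim M$.

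Let $Y$ be the derivative of $F$ in the variable occupied by $x$. Let $u=(u_J)_J$ range over the jets of polynomials in the variables occupied by $\xi$. Contract the modes $J$ and the mode of $x$ to define the polynomial $Y_u=\sum_J\partial_JY[u_J]$. Set
$$a=j_{(\xi,\eta)}F(\cdot,x,\cdot),\qquad Lu=j_{(\xi,\eta)}Y_u,\qquad\phi(u)=\langle(F+Y_u)(z_0),v\rangle=\phi(0)+\langle\psi,u\rangle.$$
For $u_*=(e,0,\dots,0)$, we have
$$\phi(u_*)=\langle F(z_1),v\rangle,\qquad|a+Lu_*|+|L|\lesssim|F|_{z_1}.$$
Since derivatives commute, $\psi-L^*\mu$ is the jet at $\xi$ of the polynomial
$$Q_\mu(z)=\langle Y(z,\eta),v\rangle-\sum_S\langle\partial_SY(z,\eta),\mu_S\rangle,$$
where the mode of $x$ is left uncontracted. This polynomial depends only on $(F,t,\mu)$.

For $0<s\le1$, let $(u,\mu)$ be the unique solution of
$$u=s(\psi-L^*\mu),\qquad s\mu=a+Lu.$$
Both vectors are square integrable, and direct expansion gives
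$$\phi(u_*)=\phi(u)+\langle Q_\mu(\xi),e\rangle+\langle\mu,a+Lu_*\rangle-s^{-1}\big(|u|^2+s^2|\mu|^2\big).$$

Put $N=\mathbb E(|u|^2+s^2|\mu|^2)$. Apply the hypothesis on $v$ to $F+Y_{u+G}$, and the hypothesis on $e$ to $s^2Q_{\mu+s^{-2}G}$. The added noise has mean zero, and the channel bound controls the additional information. We obtain
$$\mathbb E\phi(u)\lesssim N+M,\qquad\mathbb E\langle Q_\mu(\xi),e\rangle\lesssim N+s^{-2}M.$$
Also $\mathbb E\langle\mu,a+Lu_*\rangle\lesssim N+s^{-2}M$. Thus $\mathbb E\phi(u_*)\le(C-s^{-1})N+Cs^{-2}M$, with $C\ge1$ independent of $s$. Take $s=1/C$. ∎

The idea of the next coupling is due to Hua, Song and Tudose [21].

**Lemma 2.6.** *Let $\xi$ and $m\in L_2$ be functions of $\Omega$. Suppose that $\mathbb E\langle y,m\rangle\le w(y\mid\xi)$ for all $y\in L_2(\Omega)$. Then there is a standard Gaussian vector $z$, independent of $\xi$, such that*
$$\mathbb E[e^{\langle\theta,z-m\rangle}\mid\Omega]\le e^{|\theta|^2/2}\quad\text{for all }\theta.$$

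*Proof.* Let $f$ be a maximum of finitely many affine functions. Take for $y$ a subgradient of $f$ at $m$, restricted to an event determined by $\xi$. The hypothesis gives $\mathbb E[f(m)\mid\xi]\le\mathbb Ef(G)$. We condition on $\xi$ and will draw $z$ from $(\xi,m)$.

The desired property of the law of $(m,z)$ is closed under weak limits. Replacing $m$ by conditional expectations, we may therefore assume that it takes finitely many values $m_i$, with probabilities $p_i>0$. The smooth function
$$(a,b)\mapsto\mathbb E\log\sum_ip_ie^{\langle a_i,G\rangle+b_i}-\sum_ip_i(\langle a_i,m_i\rangle+b_i)$$
is bounded below by $\log\min_ip_i$. Its gradient thus tends to zero along some sequence.

Given $G$, select the label $i$ with probability proportional to $p_ie^{\langle a_i,G\rangle+b_i}$. Along the sequence, the probability of label $i$ tends to $p_i$, and $\mathbb E[G\mid i]\to m_i$. Given $i$, the vector $G$ has a log-concave density with respect to the standard Gaussian law. It is therefore 1-subgaussian about its mean, by the Bakry–Émery criterion and Herbst's argument. Pass to a limit. ∎

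## 3 Key Rank Estimate

Consider tensors $B$ with input modes $[r]$ and one output mode. The *partition rank* $\operatorname{pr}(B)$ [22] is the least number of terms $q\otimes q'$ that sum to $B$. Here each $q$ involves a nonempty set of input modes, and $q'$ involves all the remaining modes. Define
$$\mathfrak r(B)=\inf_L\{\operatorname{pr}(L)+|B-L|^2\},\qquad\rho(B)=-\log\mathbb Ee^{-|B[g^1,\dots,g^r]|^2}.$$
The function $\mathfrak r$ is a distortion. For $r=0$, both functions equal $|B|^2$.

The function $\rho$ is a Gaussian version of analytic rank, whose relation to partition rank has been studied over finite fields [23,24]. Kane [25] proved a structure theorem for Gaussian polynomials with large small-ball probabilities. We need an estimate that is linear in $\rho$ and stable across scales.

**Proposition 3.1.** *For each $1\le r\le d$, there is a distortion $\mathcal V$ such that $\mathfrak r\lesssim\mathcal V\le|\cdot|^2$ and*
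$$\mathcal V(64B)\le2\mathcal V(B)+C\rho(B),\qquad C=C(r).$$

### 3.1 Small balls modulo a regular system

A *system* $\mathcal T=(T_\nu)$ is a finite family of tensors. Each has a set of input modes $I_\nu\subset[r]$ and its own Euclidean output space. One member, $T_0$, has $I_0=[r]$. The others are called *generators* and have $I_\nu\neq\emptyset$.

A *row* of a generator is obtained by fixing its output coordinate. The *ideal* of $\mathcal T$ is spanned by the tensors $q\otimes q'$ of the same shape as $T_0$ in which $q$ is a row of a generator.

For $\emptyset\ne S\subset I_\nu$, let $T_\nu^S$ denote $T_\nu$ viewed as a linear map from the modes $S$ to all its other modes. Put
$$\operatorname{def}(\mathcal T)^2=\sum_{\nu,\mu}\ \sum_{\emptyset\ne S\subset I_\nu\cap I_\mu}\big|T_\nu^S(T_\mu^S)^*-\mathbf 1_{\{\nu=\mu\ne0,\ S=I_\nu\}}\mathrm{Id}\big|^2,$$
$$\mathfrak d(\mathcal T)=\min_{\mathcal T^\circ}\big\{|\mathcal T-\mathcal T^\circ|+\operatorname{def}(\mathcal T^\circ)\big\},$$
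where $\mathcal T^\circ$ has the same shape as $\mathcal T$. The function $\mathfrak d$ is 1-Lipschitz.

**Lemma 3.2.** *For every $L$ in the ideal of $\mathcal T$,*
$$|T_0|\le c_r\big(\rho(L+T_0)^{1/2}+\mathfrak d(\mathcal T)\big),$$
*where $c_r\ge1$ depends only on $r$.*

*Proof.* We use induction on $r$. For $r=0$ we have $L=0$, and the claim is immediate.

Let $r\geq1$, and let $\mathcal T^\circ$ attain $\mathfrak d=\mathfrak d(\mathcal T)$. Stack the maps $T_\nu^{\{1\}}$ of the generators with $I_\nu=\{1\}$ into a matrix $Q$. Stack those of all other members containing mode 1 into a matrix $A$. Define $Q_\circ,A_\circ$ from $\mathcal T^\circ$ in the same way. Each of
$$|A-A_\circ|,\quad|Q-Q_\circ|,\quad|A_\circ A_\circ^*|,\quad|A_\circ Q_\circ^*|,\quad|Q_\circ Q_\circ^*-\mathrm{Id}|$$
is at most $\mathfrak d$. So an orthogonal projection $\Pi'$ of rank $k$, on the appropriate space, satisfies
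$$|A_\circ\Pi'|^2\le\sqrt k\,\mathfrak d,\qquad|Q_\circ^*\Pi'|^2\ge k-\sqrt k\,\mathfrak d.$$
Applied to spectral projections, these bounds show that $A$ has $O(\mathfrak d^2)$ singular values above 1, and that $QQ^*$ has $O(\mathfrak d^2)$ eigenvalues below $1/4$.

Let $\Pi$ project onto the span of the range of $Q^*$ and the right singular vectors of $A$ with singular value above 1. Then
$$Q(1-\Pi)=0,\qquad\|A(1-\Pi)\|\le1,\qquad\Pi=Q^*K+\Pi',$$
where $\|K\|\le2$ and $\Pi'$ is a projection of rank $O(\mathfrak d^2)$. Split $A_\circ=A_1+A_2$ into its parts with singular values above 1 and at most 1. Then $|A_1|\le\mathfrak d$, $|A_2Q^*|\le2\mathfrak d$, and $|A_2\Pi'|\lesssim\mathfrak d$. Hence
$$|A\Pi|\lesssim\mathfrak d.\tag{3.1}$$

Let $\mathcal T[x]$ be the system obtained by contracting mode 1 with $x$ and deleting the generators with $I_\nu=\{1\}$. For standard Gaussian $x$,
$$\mathbb E\operatorname{def}(\mathcal T^\circ[x])^2\le3\operatorname{def}(\mathcal T^\circ)^2.\tag{3.2}$$
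Indeed, suppose two members both contain mode 1. Their contraction over $S\not\ni1$ becomes a quadratic form in $x$. Its mean is their contraction over $S\cup\{1\}$, and its variance is at most twice the squared norm of their contraction over $S$. If at most one of them contains mode 1, the corresponding term keeps its mean square.

Put $\bar x=(1-\Pi)x$ and $B=L+T_0$. The tensor $L[\bar x]$ lies in the ideal of $\mathcal T[\bar x]$. By induction,
$$\rho(B[\bar x])^{1/2}\ge f(x):=\big(c_{r-1}^{-1}|T_0[\bar x]|-\mathfrak d(\mathcal T[\bar x])\big)_+,$$
and $f$ is 2-Lipschitz. Anderson's inequality, the Gibbs formula and the transport inequality give
$$\rho(B)\ge-\log\mathbb Ee^{-f(x)^2}=\inf_\nu\Big\{\int f^2d\nu+\mathsf D\big(\nu\|N(0,\mathrm{Id})\big)\Big\}\ge\tfrac19\mathbb Ef(x)^2.$$
By (3.1) and (3.2), $\|f(x)\|_{L_2}\ge c_{r-1}^{-1}|T_0|-O(\mathfrak d)$. This completes the induction. ∎

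### 3.2 A variational regularization

*Proof of Proposition 3.1.* Fix a small $\epsilon_r\le1/4$, and put $\epsilon_{k}=\epsilon_{k+1}^{10}$ for $k<r$. Write $\epsilon_I=\epsilon_{|I|}$. Define
$$\mathcal V(B)=\min\Big\{|E|^2+\sum_{\emptyset\ne I\subset[r]}\epsilon_I\,s_{\epsilon_I}(B_I):\ B=E+\sum_IB_I\Big\},$$
where $B_I$ is viewed as a linear map from the modes $I$ to the other modes. This is a distortion by Rotfel'd's inequality, and $\mathcal V\le|\cdot|^2$.

Fix a minimizer, and let $v_I=\epsilon_Is_{\epsilon_I}(B_I)\le\mathcal V(B)$. Form a system with $T_0=E$ and with generators $T_I$ whose rows are the right singular vectors of $B_I$ for its nonzero singular values. Let $\Pi_I$ project onto their span. We claim that
$$\operatorname{def}(\mathcal T)^2\lesssim\epsilon_r\mathcal V(B),\tag{3.3}$$
with a constant independent of $\epsilon_r$. We prove this by perturbing the minimizer.

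*The residual against a generator.* Put $\alpha=\epsilon_I$. Varying $B_I$ on its row space gives
$$2E\Pi_I=\alpha^2B_I(B_I^*B_I)^{\alpha/2-1}.$$
Moving a singular component of $B_I$, of size $\sigma>0$, into $E$ cannot lower the cost. Thus $\sigma^2+\alpha^2\sigma^\alpha\ge\alpha\sigma^\alpha$, which implies
$$\sigma^{2-\alpha}\ge\alpha/2,\qquad\sigma\ge\alpha,\qquad\sigma^\alpha\ge1/2.$$
Consequently,
$$\operatorname{rank}B_I\le2v_I/\alpha,\qquad|E\Pi_I|^2\le\alpha^2v_I.\tag{3.4}$$
Once $\epsilon_r$ is fixed, the first bound gives $\mathfrak r\lesssim\mathcal V$.

*The residual against itself.* Moving the top singular component of $T_0^S$ into $B_S$ shows that $\|T_0^S\|^2\le\epsilon_S$. Hence
$$|T_0^S(T_0^S)^*|^2\le\epsilon_S|E|^2.\tag{3.5}$$

*The generators.* Let $\emptyset\ne S\subsetneq I$, $\alpha=\epsilon_I$ and $\beta=\epsilon_S\le\alpha^{10}$. Write $B_I=\sum_i\sigma_iu_iq_i^*$. For an integer $b\ge0$, band $b$ consists of the indices with $2^b\alpha\le\sigma_i<2^{b+1}\alpha$. For a projection $\Pi$ on the modes $S$, put
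$$M=\sum_{i\in\text{band }b}\sigma_iu_i\big((\Pi\otimes\mathrm{Id})q_i\big)^*,\qquad m_b=\sum_{i\in\text{band }b}|(\Pi\otimes\mathrm{Id})q_i|^2.$$
Move $M$ from $B_I$ to $B_S$. By subadditivity and $(1-m)^{\alpha/2}\le1-\alpha m/2$, this lowers $v_I$ by at least $\frac14\alpha^22^{b\alpha}m_b$. It must raise $v_S$ by at least as much. We use this for two choices of $\Pi$.

First let $\Pi$ have rank one. Then $v_S$ rises by at most $\beta(4^bm_b)^{\beta/2}$. Therefore
$$m_b\le4\beta\alpha^{-2}2^{-b\alpha/2}\le1.\tag{3.6}$$
Summing over $b$ gives $\|T_I^S\|^2\lesssim\beta\alpha^{-3}$. With (3.4), this yields
$$|T_I^S(T_I^S)^*|^2\lesssim\beta\alpha^{-4}v_I\le\alpha v_I.\tag{3.7}$$

Next let $\Pi=\Pi_S$. As a map from the modes $S$, the tensor $M$ has operator norm at most $2^b$, by (3.6). Adding it to $B_S$ does not increase the rank, and multiplies each nonzero singular value by at most $1+2^b/\beta$. So $v_S$ rises by at most
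$$\big((1+2^b/\beta)^\beta-1\big)v_S\lesssim\sqrt\beta\,(b+1)2^{b\beta}v_S.$$
Summing the resulting bounds on $m_b$, we obtain
$$|T_I^S(T_S^S)^*|^2=\sum_bm_b\lesssim\sqrt\beta\,\alpha^{-4}v_S\le\alpha v_S.\tag{3.8}$$

The rows of each generator are orthonormal. Together with (3.4) and (3.8), this controls all terms of the defect in which $S$ is the full input set of one of the generators involved. The other terms are controlled by (3.5), (3.7) and $|AA'^*|^2\le|AA^*|\,|A'A'^*|$. This proves (3.3).

The tensor $\sum_IB_I$ lies in the ideal of $\mathcal T$. Lemma 3.2 now gives $|E|^2\lesssim\rho(B)+\epsilon_r\mathcal V(B)$. Since
$$\mathcal V(64B)\le64^2|E|^2+64^{\epsilon_r}\mathcal V(B),$$
the proposition follows when $\epsilon_r$ is small enough in terms of $r$. ∎

## 4 Proofs of the Main Results

### 4.1 A chaining inequality for random polynomials

**Proposition 4.1.** *In Setting (S), let $r<d$, and let $x$ be a function of $t$ that is subgaussian over $\xi$ with constant $\lesssim1$. Let $h'$ be a copy of $h$ independent of $\Omega$. Then every polynomial $F$ that is a function of $\Omega$ and has $\mathbb E|F|_\xi^2<\infty$ satisfies*
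$$\mathbb E\langle F(\xi),x\rangle\lesssim w(F(\xi)\mid\xi)+w(j_{\xi+h'}F\mid t,h+h').$$

*Proof.* By homogeneity, assume that the right side is at most 1. Throughout, $p_j$ denotes a nonnegative sequence with $\sum_{j\in\mathbb Z}2^{-j}p_j\lesssim1$, which may change from line to line. This class of sequences is preserved by bounded shifts and by passing to
$$\sum_{i\le j}2^{(j-i)/2}p_i+\sum_{i>j}2^{-3(i-j)/2}p_i.\tag{4.1}$$
By Lemma 2.1 and the symmetry of $h'$,
$$\mathsf R(2^jF(\xi)\mid\xi)+\mathsf R(2^j\,j_{\xi\pm h'}F\mid t,h\pm h')\le p_j.\tag{4.2}$$

**Step 1: compressing the jet given $t$.** We claim that there are polynomials $\hat F_j$, drawn from $\Omega$, with
$$\mathsf I(\hat F_j;\Omega\mid t)+4^j\mathbb E|F-\hat F_j|_\xi^2\le p_j.\tag{4.3}$$
The proof uses the independence of $h+h'$ and $h-h'$. A similar rotation appears in [10].

Start with $\hat F=0$, and treat the sets $J\subset[r]$ in order of decreasing size. Suppose that $\mathsf I(\hat F;\Omega\mid t)\le p_j$, and that $4^j\mathbb E|\partial_{J'}(F-\hat F)(\xi)|^2\le p_j$ for all $J'\supsetneq J$. Put $Y=2^j\partial_J(F-\hat F)(\xi)$.

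By Taylor expansion, replacing $\xi$ by $\xi\pm h'$ changes $Y$ by at most $p_j$ in mean square. Thus (4.2) gives $\mathsf R(Y\mid t,\hat F,h\pm h')\le p_j$. By (2.3), $\mathsf I(h+h';h-h'\mid t,\hat F)\le p_j$. Lemma 2.3 then gives $\mathsf R(Y\mid t,\hat F)\le p_j$.

Add the monomial $z\mapsto2^{-j}\hat Y[z^J]$ to $\hat F$, where $\hat Y$ is optimal. This affects only the coefficients indexed by subsets of $J$. After the last set, (4.3) holds.

**Step 2: compressing each coefficient given the point.** We claim that, for every $J$,
$$\mathsf R_{\mathfrak r}(2^j\partial_JF(\xi)\mid\zeta,U)\le p_j.\tag{4.4}$$
For $J=\emptyset$ this follows from (4.2). Otherwise, put
$$\omega=(\zeta,U^{J^c}),\qquad V=U^J,\qquad a_j=\mathsf R_{\mathcal V}(2^j\partial_JF(\xi)\mid\omega).$$
The tuple $V$ is standard Gaussian and independent of $(t,\omega)$. All information quantities in this step are conditional on $\omega$.

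Let $Q(v)=2^j\hat F_{j+6}(\zeta^J+v,\xi^{J^c})$, and let $D$ be its top coefficient. By (2.2), (4.2) and (4.3),
$$\mathsf I(Q;V)\le p_j,\qquad\mathsf R(Q(V)\mid V)\le p_j,\qquad\mathsf R_{\mathcal V}(D)\le2a_j+p_j.$$
Let $\hat y$ and $\tilde D$ be optimal for the last two costs. Let $Q'$, with top coefficient $D'$, be a conditionally independent copy of $Q$ given $(\omega,V,\hat y,\tilde D)$. Because $\tilde D$ is drawn from $(D,\omega)$,
$$\mathsf I(Q';Q,V\mid\tilde D)\le\mathsf I(Q;V,\hat y\mid\tilde D)\le\mathsf I(Q;V)+\mathsf I(Q;\hat y\mid V)\le p_j.$$
It follows that
$$\mathsf I(V;Q,Q')\le p_j,\qquad\mathsf I(D;D')\le\mathsf I(D;\tilde D)+p_j.$$
Also $\mathbb E|(Q-Q')(V)|^2\le p_j$, since $Q(V)$ and $Q'(V)$ are both close to $\hat y$.

By Anderson's inequality, applied to one variable at a time, deleting the lower-order terms of $Q-Q'$ can only increase $\mathbb E_Ge^{-|(Q-Q')(G)|^2}$. The Gibbs formula therefore gives
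$$\mathbb E\rho(D-D')\le\mathbb E|(Q-Q')(V)|^2+\mathsf I(V;Q,Q')\le p_j.$$
Since $\mathbb E\mathcal V(D-D')\le4\mathbb E\mathcal V(D-\tilde D)$, Proposition 3.1 yields
$$\mathsf R_{\mathcal V}(64D)\le\mathsf I(D;\tilde D)+8\mathbb E\mathcal V(D-\tilde D)+p_j\le16a_j+p_j.$$
By (2.2) and (4.3), we conclude that $a_{j+6}\le32a_j+p_j$.

The sums $\sum_{j\le N}2^{-j}a_j$ are finite, because $a_j\le4^j\mathbb E|F|_\xi^2$. Multiplying the recursion by $2^{-j-6}$ and summing gives $\sum_j2^{-j}a_j\lesssim1$. Now (4.4) follows from (2.1) and $\mathfrak r\lesssim\mathcal V$.

**Step 3: constructing a chain.** Call a filtration $(\mathcal B_j)_{j\in\mathbb Z}$ *admissible* if it is trivial for $j$ near $-\infty$ and $\mathsf I(\mathcal B_j;\Omega)\le p_j$. For $j$ above a fixed index, we may adjoin to $\mathcal B_j$ a variable $N_j$ drawn from $(\Omega,\mathcal B_j)$ with $\mathsf I(N_j;\Omega\mid\mathcal B_j)\le p_j$. The information at level $j$ then increases by at most $\sum_{i\le j}p_i$, so the filtration remains admissible.

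A *chain* is a sum of polynomials $P=\sum_jP_j$, where $P_j$ is $\mathcal B_j$-measurable, vanishes for $j$ near $-\infty$, and satisfies $4^j\mathbb E|P_j|_\xi^2\le p_j$. By Cauchy–Schwarz and (4.1), its partial sums satisfy
$$4^j\mathbb E|P-P_{\le j}|_\xi^2\le p_j.\tag{4.5}$$

For a tensor $B$ with an input mode $l$, define
$$\kappa_l(B)=\inf\{|E|^2+k+s_{1/2}(M):B=E+L+M\}.$$
Here $M$ is viewed as a map from mode $l$ to the other modes. The tensor $L$ is a sum of $k$ products, none of which splits off exactly the mode $l$. Note that $\kappa_l(B)\le2\kappa_l(B')+2|B-B'|^2$.

We will construct a chain $P$ such that $P(\xi)=F(\xi)$ and
$$\mathbb E\kappa_l\big(2^j\partial_J(F-P)(\xi)\big)\le p_j\qquad(l\in J\subset[r]).\tag{4.6}$$
Start with $P=0$, and again treat the sets $J$ in order of decreasing size. Suppose that (4.6) holds for all strict supersets of $J$. Put $Y_j=2^j\partial_J(F-P_{\le j})(\xi)$.

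*(i) Compression given $t$.* Let $W=(\mathcal B_j,t,\hat F_j)$, so that $\mathsf I(W;h)\le p_j$. Put
$$H=2^j(\hat F_j-P_{\le j}),\qquad Y=\partial_JH(\xi).$$
For $l\notin J$, let $W_l=(W,h^{[r]\setminus l})$. Up to a function of $W_l$, we have $Y=B[h^l]$, where $B=\partial_{J\cup l}H(\xi)$ is a function of $W_l$. By (4.3), (4.5) and (4.6), $\mathbb E\kappa_l(B)\le p_j$. Choose a corresponding decomposition $B=E+L+M$.

Lemma 2.2 gives $\hat u$, at information cost $p_j$, such that $v=h^l-\hat u$ is $N(0,4\,\mathrm{Id})$ and independent of $W_l$. It remains to compress $B[v]$. Given $W_l$, the term $E[v]$ has mean square $4|E|^2$, and $\operatorname{pr}(L[v])\le k$. Estimating $M[v]$ from $M[v]+G$ costs
$$\sum_i\Big(\tfrac12\log(1+4\sigma_i^2)+\frac{4\sigma_i^2}{1+4\sigma_i^2}\Big)\lesssim s_{1/2}(M),$$
where the $\sigma_i$ are the singular values of $M$. Thus $\mathsf R_{\mathfrak r}(Y\mid W,h^{[r]\setminus l})\le p_j$. For $l\in J$, this cost is zero.

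By Lemma 2.3 and (2.3),
$$\mathsf R_{\mathfrak r}(Y\mid W,h^{>l})\lesssim\mathsf R_{\mathfrak r}(Y\mid W,h^{\ge l})+\mathsf R_{\mathfrak r}(Y\mid W,h^{[r]\setminus l})+\mathsf I(W;h).$$
Since $Y$ is a function of $(W,h)$, iterating over $l=1,\dots,r$ gives $\mathsf R_{\mathfrak r}(Y\mid W)\le p_j$. By (2.1), (2.2) and (4.3), we get $\mathsf R_{\mathfrak r}(Y_j\mid\mathcal B_j,t)\le p_j$.

*(ii) Removing $t$.* By (4.4), $\mathsf R_{\mathfrak r}(Y_j\mid\mathcal B_j,\zeta,U)\le p_j$. Lemma 2.4 therefore gives $\mathsf R_{\mathfrak r}(Y_j\mid\mathcal B_j)\le p_j$.

Put $D=\partial_J(F-P)(\xi)$. Choose $j_0$ with $2^{j_0}\mathbb E|D|^2\le1$, and set $D_{j_0}=0$. For $j>j_0$, let $2^jD_j$ be an optimal approximant of $Y_j$, and adjoin it to $\mathcal B_j$. By (4.5), $\mathbb E\mathfrak r(2^j(D-D_j))\le p_j$.

*(iii) Splitting the coefficient.* For $j\ge j_0$, use the definition of $\mathfrak r$ at scale $2^j$ to write
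$$D-D_j=L_j+E_j,\qquad D_{j+1}-D_j=L_j'+E_j'.$$
We take $L_{j_0}=0$, and choose $E_j'$ as a function of $D_{j+1}-D_j$. The partition ranks of $L_j,L_j'$ and the squared norms of $2^jE_j,2^jE_j'$ all have mean at most $p_j$. The tensor
$$R_j:=E_j-E_{j+1}-E_j'=L_j'-L_j+L_{j+1}$$
is therefore small in both senses: $b_j=\operatorname{pr}(R_j)+4^j|R_j|^2$ has mean at most $p_j$. Since $E_{j_0}=D$ and $E_j\to0$ in $L_2$,
$$D=\sum_jE_j'+R,\qquad R=\sum_jR_j.$$

Lemma 2.2 gives $\hat u_j$ such that $\xi-\hat u_j$ is $N(0,5\,\mathrm{Id})$ and independent of $E_j'$. Its information cost is at most $4\mathsf I(E_j';\xi)\le p_j$. Adjoin $\hat u_j$ to $\mathcal B_{j+1}$, and add the polynomial
$$z\mapsto E_j'[(z-\hat u_j)^J]$$
to $P_{j+1}$. Its squared jet norm at $\xi$ has mean $\lesssim\mathbb E|E_j'|^2$, so $P$ is still a chain. The coefficients treated earlier are unchanged, and now $\partial_J(F-P)(\xi)=R$.

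If $J=\emptyset$, all the $L_j$ and $L_j'$ vanish, so $R=0$. Otherwise, fix $l\in J$ and a shortest product decomposition of $R_i$. Let $\Pi_i$ project onto the span of those factors that involve only mode $l$. Then $R_i(1-\Pi_i)$ is a sum of at most $b_i$ products of the kind allowed in $\kappa_l$. The map $R_i\Pi_i$ has rank at most $b_i$, so
$$s_{1/2}(2^jR_i\Pi_i)\le b_i^{3/4}|2^jR_i|^{1/2}\le2^{(j-i)/2}b_i.$$
Placing the terms with $i>j$ in the Hilbert–Schmidt part, we get
$$\kappa_l(2^jR)\lesssim\sum_{i\le j}2^{(j-i)/2}b_i+\sum_{i>j}2^{-3(i-j)/2}b_i.$$
By (4.1), this proves (4.6) for $J$ and completes the construction.

**Step 4: summing the chain.** We have $F(\xi)=\sum_jP_j(\xi)$ in $L_2$. Apply (2.4) to each $2^jP_j$:
$$\mathbb E\langle F(\xi),x\rangle\lesssim\sum_j2^{-j}\big(4^j\mathbb E|P_j|_\xi^2+\mathsf I(\mathcal B_j;\Omega)\big)\lesssim1.\qquad∎$$

### 4.2 Proof of Theorem 1.2

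For $r=0,\dots,d$, we construct a standard Gaussian tuple $g=(g^1,\dots,g^r)$ with two properties.

1. $\mathbb E[g^1\otimes\cdots\otimes g^r\mid X]=c\,X^1\otimes\cdots\otimes X^r$, where $c>0$ depends only on $r$ and $d$.
2. For each $l>r$, the vector $X^l$ is subgaussian over $(g,X^{r+1},\dots,X^{l-1})$ with constant $\lesssim1$.

The case $r=0$ is the hypothesis, and the case $r=d$ gives the coupling in the theorem. The moment comparison then follows from Jensen's inequality.

Suppose that both properties hold for some $r<d$. Use Setting (S) with $t=(X,g)$, and let $x=X^{r+1}$. By fact (b) of Section 2.3, property 2 also holds with $\xi$ in place of $g$.

Consider the Hilbert space of polynomials $F$ that are functions of $\Omega$, with squared norm $\mathbb E|F|_\xi^2$. On this space, Proposition 4.1 bounds the linear functional $\mathbb E\langle F(\xi),x\rangle$ by a sum of two continuous sublinear functionals. By the Hahn–Banach theorem, it splits into two linear functionals, each dominated by one of them. The first depends only on $F(\xi)$. Hence $x=C(m+e)$, where $C=C(d)$ and $m,e\in L_2(\Omega)$ satisfy
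$$\mathbb E\langle y,m\rangle\le w(y\mid\xi),\qquad\mathbb E\langle F(\xi),e\rangle\le w(j_{\xi+h'}F\mid t,h+h')\tag{4.7}$$
for all $y$ and $F$.

We check that $e$ is subgaussian over $\xi$ given $t$. Let $F$ be any random polynomial with bounded coefficients, and apply (4.7) to $\mathbb E[F\mid\Omega]$. Take the pair $(h',Z)$ in the definition of $w$ to be conditionally independent of $F$ given $\Omega$. Given $(t,h+h')$, the vector $Z$ is standard Gaussian, and $j_{\xi+h'}F$ is a function of $F$. The Gibbs formula gives
$$\mathbb E\langle j_{\xi+h'}F,Z\rangle\le\tfrac12\mathbb E|F|_{\xi+h'}^2+\mathsf I(F;Z\mid t,h+h')\le4^r\mathbb E|F|_\xi^2+\mathsf I(F;\Omega\mid t).$$
Taking the supremum over $Z$ proves the assertion.

Now take $z$ from Lemma 2.6. It is standard Gaussian and independent of $\xi$. By the Gibbs formula given $\Omega$, the vector $z-m$ is also subgaussian over $\xi$ given $t$. Thus
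$$Cz=x+e',\qquad e'=C(z-m-e),$$
where $e'$ is subgaussian over $\xi$ given $t$ with constant $\lesssim1$. Fact (c) gives
$$C\,\mathbb E[\xi^1\otimes\cdots\otimes\xi^r\otimes z\mid t]=g^1\otimes\cdots\otimes g^r\otimes x.$$
So the standard Gaussian tuple $(\xi/2,z)$ has property 1. By Lemma 2.5, each $X^l$ with $l>r+1$ is subgaussian over $(\xi,Cz,X^{r+2},\dots,X^{l-1})$. Rescaling gives property 2. ∎

### 4.3 Proof of Theorem 1.5

Let $N=\lceil\exp(m^{2/3}\log m)\rceil$. Let $X^1,X^2$ be independent uniform sign vectors in $\mathbb R^m$, and let $\tau$ be independent of them and uniform on $[N]$. Define $X^3\in\mathbb R^{N\times m}$ by $X^3_{\tau,i}=X_i^1X_i^2$, with all other rows zero. Padding with zeros puts the three vectors in a common dimension. Set
$$W_k=\sum_{i=1}^me_i\otimes e_i\otimes e_{k,i},\qquad T=\{W_1,\dots,W_N\}.$$
Then $Z_T(X)=m$. Conditioning on $g^1,g^2$ gives $\mathbb EZ_T(g)\le\sqrt{2m\log(2N)}$. This proves the second assertion.

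Given $\tau$, the nonzero entries of any two of the three vectors are independent signs. Jensen's inequality therefore gives the first assertion for $|I|\le2$.

For $I=[3]$, let $(\delta_i^1,\delta_i^2,\delta_i^3)$, $i\in[m]$, be independent and uniform on $\{000,011,101,110\}$. Obtain $\tilde X^l$ by multiplying the $i$th coordinate of $X^l$ (the $i$th column, for $l=3$) by $\delta_i^l$. The mean of $\delta_i^1\delta_j^2\delta_k^3$ is $0$ if $i=j=k$, and $1/8$ otherwise. Hence
$$A[X]=\langle A,W_\tau\rangle+8\,\mathbb E_\delta A[\tilde X].$$
Given $\tau$ and $\delta$, the nonzero entries of $\tilde X$ are independent signs. So the last term has $L_q$ norm $\lesssim\|A[g]\|_{L_q}$.

For the other term, let $a$ be the largest absolute value of an entry of $A$. We have $\|A[g]\|_{L_q}\gtrsim|A|+q^{3/2}a$. If $q\ge m^{2/3}$, then $|\langle A,W_\tau\rangle|\le ma\le q^{3/2}a$. If $2\le q\le m^{2/3}$, the orthogonality of the $W_k$ gives
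$$\|\langle A,W_\tau\rangle\|_{L_q}\le N^{-1/q}\sqrt m\,|A|\le|A|.\qquad∎$$

## 5 Discussions: Why Self-Normalization?

In the example above, the form $W_k$ takes the value $m$ with probability $1/N$. Its Gaussian moments allow this, because a Gaussian triple can reach that value by making three coordinates large. At such a point, however, the derivatives of the form are also large. The triple $X$ reaches the same value while the jet norm of $W_k[x^1,x^2,\cdot\,]$ stays of order $\sqrt m$. Moments cannot distinguish these two mechanisms, whereas the tests of Definition 1.1 can.

The results have some limits. We have not optimized $C_d$, and the majorizing measure is obtained by duality, so finding one for a given set remains a separate task. Corollary 1.4 concerns deterministic index sets, while the spectral flatness constraints in [1] depend on the dictionaries. We do not derive a new sample complexity for that model.

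## 6 Conclusion

The expected supremum of a Gaussian chaos of any order is determined, up to a constant, by a majorizing measure on scalar self-normalized tests. The same tests give a condition under which dependent factors can be replaced by independent Gaussian ones, simultaneously for all index sets. Domination of scalar moments does not suffice for this in order three.
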